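# The Number and the Types of Radon Measures on a Compact Space

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that, relative to a supercompact cardinal, the following two statements can hold together for all infinite compact spaces $X$. First, $X$ carries at most $|X|$ mutually singular Radon probability measures. Second, for every infinite $\kappa$, $X$ carries a homogeneous Radon measure of Maharam type $\kappa$ iff $X$ maps onto $[0,1]^\kappa$. So, two questions of Haydon cannot be settled by examples in $ZFC$, however large.

Each statement requires large cardinals. Without large cardinals, we obtain the second one for all $\kappa\le\beth_\omega$, and in particular for $\omega_1$ and $\mathfrak c$ at once.

## §0. Introduction.

A compact metric space carries an atomless measure iff it maps onto $[0,1]$, and it never has more mutually singular measures than points. Haydon asked how far these two facts extend to general compact spaces. Counterexamples are known under various axioms. In this paper, we construct a model in which there are none.

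We first fix some terminology. Spaces are Hausdorff, and a *measure* on a compact space is a Radon probability measure. $\mathfrak B_I$ is the measure algebra of $2^I$, with its usual measure $m$. If $J\subseteq I$, we regard $\mathfrak B_J$ as a subalgebra of $\mathfrak B_I$. Each element of $\mathfrak B_I$ lies in $\mathfrak B_a$ for some countable $a$.

For infinite $\kappa$, a measure has *type* $\kappa$ iff its measure algebra is isomorphic to $\mathfrak B_\kappa$; note that this includes homogeneity. By Maharam's Theorem [17], every measure has a normalized restriction which either is a point mass or has some infinite type. A compact space which maps onto $[0,1]^\kappa$ always carries a measure of type $\kappa$ (see [7], §531).

**Definition.** $HP(\kappa)$ says that every compact space which carries a measure of type $\kappa$ maps continuously onto $[0,1]^\kappa$.

$MP(\kappa)$ says that whenever $\epsilon>0$ and $b_\xi\in\mathfrak B_I$ satisfy $m(b_\xi)\ge\epsilon$ for $\xi<\kappa$, there is an $S\in[\kappa]^\kappa$ such that $\{b_\xi:\xi\in S\}$ is centered.

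In the language of [7], these say that $\kappa$ has *Haydon's property* and that $\kappa$ is a *measure-precaliber*.

$HP(\omega)$ is classical. Haydon [12] proved $HP(\kappa)$ for regular $\kappa$ such that $\lambda^\omega<\kappa$ for all $\lambda<\kappa$, while $HP(\omega_1)$ fails under $CH$ [13,15]. Džamonja and Kunen [3] studied the class $MS$ of compacta all of whose measures are separable. They recorded as open whether $MS$ can be exactly the class of compacta which do not map onto $[0,1]^{\omega_1}$. Fremlin [6] proved that it is, under $MA(\omega_1)$.

Plebanek [18] proved that $HP(\kappa)$ is equivalent to $MP(\kappa)$ when $cf(\kappa)\ge\omega_2$. So, $HP(\mathfrak c)$ fails under $MA$. He also refuted $HP(\omega_1)$ from a covering hypothesis which is true in the usual random real model. Thus each of these models has an exceptional cardinal. See [4,7] for more on precalibers.

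Haydon's second question (see [8]) is whether a compact $X$ can carry more than $|X|$ mutually singular measures. For infinite $X$, this is the same as asking whether $C(X)^*$ can have density greater than $|X|$. Indeed, $C(X)^*$ is the $\ell^1$-sum of the spaces $L^1(\nu)$ over a maximal singular family, and each of these has density at most $w(X)\le|X|$. Fremlin and Plebanek [8] gave consistent examples; under $MA$, there is one of size $\mathfrak c$.

**Theorem 0.0.** If $ZFC$ is consistent with a supercompact cardinal, then it is consistent with $\mathfrak c=\omega_2$ together with the following.

a. No compact space $X$ carries more than $|X|$ mutually singular measures. So, $C(X)^*$ has density exactly $|X|$ whenever $X$ is infinite.

b. For every compact $X$ and every infinite $\kappa$, $X$ carries a measure of type $\kappa$ iff $X$ maps continuously onto $[0,1]^\kappa$.

In §1, we state a hypothesis $(*)$ about colorings of countable sets, and relate it to precalibers. In §2, we show that Fremlin's theorem survives the addition of random reals, and obtain (b) in a $ccc$ extension of any model of $(*)$. In §3, we prove (a) in the same extension. We also show there that each of (a), (b) implies $2^\mu>\mu^+$ for every singular strong limit $\mu$ of cofinality $\omega$, so that large cardinals cannot be avoided.

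In §§4,5, we produce a model of $(*)$. The forcing is a variant of Radin forcing [19] with interleaved collapses, a method due to Foreman and Woodin [5] and Cummings [1]. We need particular cofinalities for products of cardinals, so we prove what we use about it.

## §1. Colorings and Precalibers.

A *coloring* is a function into $\omega$. It *separates* a set $a$ iff it is 1–1 on $a$. Let $sep(\lambda)$ be the least size of a family of colorings of $\lambda$ such that each countable subset of $\lambda$ is separated by one of them. Let $cen(\lambda)$ be the least number of centered sets which cover $\mathfrak B_\lambda\setminus\{0\}$. This is the density of the Stone space of $\mathfrak B_\lambda$.

**Definition.** $(*)$ is the conjunction of:

1. $2^{\omega_1}=\omega_2$, and every uncountable limit cardinal $\rho$ is a singular strong limit with $2^\rho=2^{\rho^+}=\rho^{++}$.
2. If $\mu>cf(\mu)=\omega$, then $sep(\mu^{++})\le\mu^+$, and every $\mu^+$-sequence of countable sets has $\mu^+$ terms which are separated by one coloring.

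The inequality in (2) is a statement about densities of box products. It was obtained at a single $\mu$ by Gitik and Shelah [10]; see also [20], §5.

Observe that $(*)$ is preserved by $ccc$ forcing of size $\omega_2$. For (1), count names. For (2), cover each name for a countable set of ordinals by a countable set in the ground model. Also, (1) implies that $\lambda^\omega=\lambda$ for all $\lambda\ge\omega_2$, except when $\lambda$ is $\mu$ or $\mu^+$ with $cf(\mu)=\omega$.

We shall use twice the fact that for regular $\tau$ there are $\tau^+$ functions from $\tau$ to $\tau$ which are *eventually different*; that is, any two of them differ from some point on. The following lemma is well known.

**Lemma 1.0.** $sep(2^\lambda)\le\lambda^\omega$ for infinite $\lambda$, and $sep(\omega_2)\le\omega_1$.

**Proof.** A countable subset of $2^\lambda$ is mapped 1–1 by restriction to some countable $c\subseteq\lambda$. There are $\lambda^\omega$ choices for $c$ together with an enumeration of a countable subset of $2^c$, and each choice gives a coloring.

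Let $f_\gamma:\omega_1\to\omega_1$ $(\gamma<\omega_2)$ be eventually different. If $a\subseteq\omega_2$ is countable, then for some $\alpha,\beta<\omega_1$ the map $\gamma\mapsto f_\gamma(\alpha)$ takes $a$ 1–1 into $\beta$. Compose it with a fixed coloring of $\omega_1$ which separates $\beta$. ★

**Lemma 1.1.** Suppose that $b_\xi\in\mathfrak B_{a_\xi}$, and that the coloring $f$ separates each $a_\xi$. Let $b^f_\xi\in\mathfrak B_\omega$ be the copy of $b_\xi$ obtained by renaming co-ordinates by $f$. If the $b^f_\xi$ are centered, then so are the $b_\xi$. Hence, $cen(\lambda)\le sep(\lambda)\cdot cen(\omega)$.

**Proof.** Consider $n$ of the indices. By the Lebesgue Density Theorem, there are a $k<\omega$ and a $\sigma\in2^k$ such that each of the $n$ copies has relative measure greater than $1-1/n$ in the cylinder given by $\sigma$. Let $F$ be the union of the $n$ finite sets $a_\xi\cap f^{-1}(\{0,\dots,k-1\})$. Each $b_\xi$ has the same relative measure in the cylinder given by $\sigma\circ f\restriction F$ as its copy had. So, the $n$ elements meet. ★

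**Theorem 1.2.** Assume $(*)$, $\mathfrak c=\omega_2$, $cen(\omega)\le\omega_1$, and $MP(\omega_1)$. Then for every infinite $\kappa$, $MP(\kappa)$ holds and $2^{cen(\kappa)}\le2^\kappa$.

**Proof.** By Lemmas 1.0 and 1.1, $cen(\kappa)\le\omega_1$ for $\kappa\le\omega_2$. If $\kappa$ is $\mu$ or $\mu^+$, where $\mu>cf(\mu)=\omega$, then $cen(\kappa)\le\mu^+$. In all other cases, $cen(\kappa)\le\kappa^\omega=\kappa$. This gives the inequality.

Now fix $b_\xi\in\mathfrak B_{a_\xi}$ $(\xi<\kappa)$, with $a_\xi$ countable and $m(b_\xi)\ge\epsilon$. We may assume that $a_\xi\subseteq\kappa$.

If $\kappa=\omega$, represent the $b_\xi$ by Borel sets. Choose a point which lies in infinitely many of them, and in no null finite intersection of them.

Suppose $\kappa=\lambda^+\ge\omega_2$. If $cf(\lambda)>\omega$, then $sep(\kappa)\le\lambda$ by Lemma 1.0 or $(*)$. So $cen(\kappa)\le\lambda$, which is enough. If $cf(\lambda)=\omega$, then one coloring $f$ separates $\kappa$ of the $a_\xi$. Since $\mathfrak c<\kappa$, the copies $b^f_\xi$ agree for $\kappa$ of these $\xi$, and Lemma 1.1 applies.

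Finally, suppose $\kappa>cf(\kappa)=\delta$. Choose cardinals $\kappa_i=(\lambda_i^\omega)^+$ $(i<\delta)$ cofinal in $\kappa$, with $\lambda_i\ge\delta+\sum_{j<i}\kappa_j$. Choose $J_i\in[\kappa]^{\kappa_i}$ such that the $a_\xi$ for $\xi\in J_i$ form a $\Delta$-system, with root $r_i$. Shrinking $J_i$, we may assume that for $\xi\in J_i$:

- $a_\xi\setminus r_i$ misses all the roots, and misses all $a_\eta$ with $\eta\in\bigcup_{j<i}J_j$;
- the least element of $\mathfrak B_{r_i}$ above $b_\xi$ is a fixed $c_i$.

By $MP(\delta)$, there is an $S\in[\delta]^\delta$ such that $\{c_i:i\in S\}$ is centered. The $b_\xi$ for $\xi\in\bigcup_{i\in S}J_i$ are conditionally independent over the union of the roots. For $\xi\in J_i$, the conditional probability of $b_\xi$ is positive on $c_i$. So, these $b_\xi$ are centered. ★

## §2. Maps onto Cubes.

We begin with the usual way of obtaining a map onto a cube; see [12,18,7].

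**Lemma 2.0.** Let $\kappa>\omega$. Suppose that whenever $c_\xi\in\mathfrak B_{\kappa\setminus\{\xi\}}$ and $m(c_\xi)\ge\frac12$ for $\xi<\kappa$, there are an $S\in[\kappa]^\kappa$ and a centered family of elements $c'_\xi\le c_\xi$ $(\xi\in S)$ of $\mathfrak B_{\kappa\setminus S}$. Then $HP(\kappa)$.

**Proof.** Identify the measure algebra of $(X,\nu)$ with $\mathfrak B_\kappa$. Let the Borel set $E_\xi\subseteq X$ correspond to $\{x:x(\xi)=1\}$. Choose closed $K^1_\xi\subseteq E_\xi$ and $K^0_\xi\subseteq X\setminus E_\xi$ whose union has measure at least $\frac34$. Let $c_\xi$ be the meet of the class of this union with its image under the reversal of co-ordinate $\xi$. Then the hypothesis applies to the $c_\xi$, and gives us $S$ and the $c'_\xi$.

Since $\mathfrak B_S$ and $\mathfrak B_{\kappa\setminus S}$ are independent, $\bigcap_{\xi\in F}K_\xi^{\sigma(\xi)}$ has positive measure for each finite $F\subseteq S$ and $\sigma\in2^F$. By compactness, the closed set $\bigcap_{\xi\in S}(K^0_\xi\cup K^1_\xi)$ maps onto $2^S$, and hence onto $[0,1]^\kappa$. Extend this map to $X$ by the Tietze Theorem. ★

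**Corollary 2.1** ([18,7])**.** If $\kappa\ge\omega_2$, then $MP(\kappa)$ implies $HP(\kappa)$.

**Proof.** Say $c_\xi\in\mathfrak B_{a_\xi}$, where $a_\xi$ is countable and $\xi\notin a_\xi$. By Hajnal's Free Set Theorem [11], some $S\in[\kappa]^\kappa$ misses $a_\xi$ for all $\xi\in S$. Shrink $S$ by $MP(\kappa)$, and let $c'_\xi=c_\xi$. ★

The Free Set Theorem is false at $\omega_1$. The idea of replacing it by the following lemma is due to Fremlin [6].

**Lemma 2.2.** Assume $MA(\omega_1)$. Suppose $\omega_1\subseteq I$ and $0\ne c_\xi\in\mathfrak B_{I\setminus\{\xi\}}$ for $\xi<\omega_1$. Then there are an uncountable $S\subseteq\omega_1$ and non-zero $c'_\xi\le c_\xi$ $(\xi\in S)$ in $\mathfrak B_{I\setminus S}$.

**Proof.** Choose finite sets $I^0_\xi\subseteq I^1_\xi\subseteq\cdots\subseteq I\setminus\{\xi\}$ and elements $b^n_\xi\in\mathfrak B_{I^n_\xi}$ with $m(c_\xi\Delta b^n_\xi)\le4^{-n}m(c_\xi)/20$. Call $s\subseteq\omega_1$ *thin* iff $|s\cap I^n_\xi|\le n$ for all $\xi\in s$ and all $n$.

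The finite thin sets, ordered by reverse inclusion, are $ccc$. To see this, take uncountably many, all of size $k$, and let $\bar s=s\cup\bigcup_{\xi\in s}I^{2k}_\xi$. We may assume that the $\bar s$ form a $\Delta$-system, and that all the $s$ have the same intersection with its root. Then $\bar s\cap s'\subseteq s$ for any two of them, so $s\cup s'$ is thin. Singletons are thin, so $MA(\omega_1)$ yields an uncountable thin $S$.

Fix $\xi\in S$. Let $d_n$ be the join of all images of $b^n_\xi\setminus b^{n+1}_\xi$ under reversals of sets of co-ordinates in $S\cap I^{n+1}_\xi$. Then $d_n\in\mathfrak B_{I\setminus S}$, and
$$m(d_n)\le 2^{n+1}\cdot4^{-n}m(c_\xi)/16 .$$
Also $b^0_\xi\in\mathfrak B_{I\setminus S}$. Let $c'_\xi=b^0_\xi\setminus\bigvee_nd_n$. This is non-zero because $\sum_nm(d_n)\le m(c_\xi)/4$. It lies below every $b^n_\xi$, and hence below $c_\xi$. ★

**Theorem 2.3.** If $\omega_2$ random reals are added to a model of $MA(\omega_1)$, then the extension satisfies $cen(\omega)\le\omega_1$, $MP(\omega_1)$, and $HP(\omega_1)$.

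**Proof.** The first two facts are standard, and hold over any ground model. The first $\omega_1$ random reals form a set of outer measure one, and the elements of $\mathfrak B_\omega$ which have density one at a given point are centered. Any $\omega_1$ non-zero elements of $\mathfrak B_{\omega_1}$ are coded in an intermediate model over which there are $\mathfrak B_{\omega_1}$-generic filters through every condition. By $ccc$, one of these filters contains uncountably many of the elements.

By Lemma 2.0 and $MP(\omega_1)$, it remains to check that the conclusion of Lemma 2.2, for $I=\omega_1$, holds in the extension. Let the forcing be $\mathfrak B_\Lambda$, where $\Lambda\cap\omega_1=\emptyset$. For $J\subseteq\omega_1$, identify $\mathfrak B_\Lambda*\dot{\mathfrak B}_J$ with $\mathfrak B_{\Lambda\cup J}$ in the usual way.

Suppose $b$ forces that $0\ne\dot c_\xi\in\dot{\mathfrak B}_{\omega_1\setminus\{\xi\}}$ for all $\xi$. Apply Lemma 2.2 in the ground model, with $I=\Lambda\cup\omega_1$, to the elements $(b,\dot c_\xi)$. We get an uncountable $S$ and conditions $(b_\xi,\dot c'_\xi)\le(b,\dot c_\xi)$ for $\xi\in S$, where $b_\xi$ forces that $0\neq\dot c'_\xi\in\dot{\mathfrak B}_{\omega_1\setminus S}$. By $ccc$, some $b'\le b$ forces that uncountably many $b_\xi$ are in the generic filter. The set of these $\xi$ is as required. ★

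**Corollary 2.4.** Start with a model of $(*)$, force $MA+\mathfrak c=\omega_2$ by a $ccc$ order of size $\omega_2$, and then add $\omega_2$ random reals. The resulting model satisfies the hypotheses of Theorem 1.2, and $HP(\kappa)$ for all infinite $\kappa$.

If we start instead with a model of $GCH$, we get $HP(\kappa)$ for all infinite $\kappa\le\beth_\omega$.

**Proof.** Apply Theorem 2.3, Theorem 1.2, and Corollary 2.1. In the second case, $\beth_\omega=\aleph_\omega$, and the proof of $MP(\kappa)$ for $\kappa\le\aleph_\omega$ did not need $(*)$. ★

## §3. Counting Measures.

We first note a bound which holds in $ZFC$.

**Lemma 3.0.** A compact $X$ carries at most $|X|^{cen(\lambda)}$ measures of type $\lambda$. The support of each of them has size at most $2^{\lambda^\omega}$.

**Proof.** Let $Z$ be the Stone space of $\mathfrak B_\lambda$, with its natural measure. If $\nu$ has type $\lambda$, the homomorphism $C(X)\to L^\infty(\nu)\cong C(Z)$ is induced by a continuous $g:Z\to X$. Then $\nu$ is the image under $g$ of the measure on $Z$, and the support of $\nu$ is $g(Z)$. Furthermore, $g$ is determined by its values on a fixed dense set. ★

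**Theorem 3.1.** In the first model of Corollary 2.4, no compact $X$ carries more than $|X|$ mutually singular measures.

**Proof.** Let $\kappa=|X|$, which we may assume is infinite. Let $\mathcal F$ be a mutually singular family. Passing to restrictions, and discarding at most $\kappa$ point masses, we may assume that each $\nu\in\mathcal F$ has an infinite type $\lambda$. For every such $\lambda$, we have $2^\lambda\le\kappa$ by $HP(\lambda)$. In particular, we may assume that $\kappa\ge\omega_2$. Write $\kappa=\rho^{+n}$, where $n<\omega$ and $\rho$ is $\omega$ or an uncountable limit cardinal.

First, suppose $n\ge2$, so that $2^\rho\le\kappa$. Let $\lambda$ be one of the types, and let $d=cen(\lambda)$. By Theorem 1.2, $2^d\le2^\lambda\le\kappa$. By Hausdorff's formula, $\kappa^d=\kappa\cdot\rho^d=\kappa$. There are at most $\kappa$ types, so $|\mathcal F|\le\kappa$ by Lemma 3.0.

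Now suppose $n\le1$. Then $\rho$ is a singular strong limit, and $2^\rho>\kappa$. So, all the types are below $\rho$, and all the supports have size less than $\rho$. Choose sets $X_\alpha\subseteq X$ $(\alpha<\kappa)$ of size $\rho$ such that every subset of $X$ of size less than $\rho$ is contained in one of them.

Let $\delta=cf(\rho)$. Write $X_\alpha$ as an increasing union of $\delta$ sets of size less than $\rho$, and let $K_{\alpha,i}$ $(i<\delta)$ be their closures. Since $\rho$ is a strong limit, each $K_{\alpha,i}$ has size less than $\rho$, and carries fewer than $\rho$ measures. Mutually singular measures have distinct normalized restrictions. So, at most $\kappa$ members of $\mathcal F$ give positive measure to some $K_{\alpha,i}$.

But every $\nu\in\mathcal F$ does so. Let $L$ be the support of $\nu$, and fix $\alpha$ with $L\subseteq X_\alpha$. If all the $K_{\alpha,i}$ were null, we could choose closed $F_i\subseteq L\setminus K_{\alpha,i}$ with $\nu(F_i)\ge\frac12$. By $MP(\delta)$ and compactness, some point would lie in $F_i$ for cofinally many $i$. This point would be in $L\setminus X_\alpha$, a contradiction. ★

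The converse below uses a familiar diagonalization (see [4]) and a space of the kind used in [8,18].

**Theorem 3.2.** Suppose that $\mu$ is a singular strong limit of cofinality $\omega$, and $2^\mu=\mu^+$. Then both (a) and (b) of Theorem 0.0 fail.

**Proof.** If $Y\subseteq2^\mu$ and $|Y|<\mu$, there is an infinite set of co-ordinates on which each member of $Y$ is constant. So, every subset of $2^\mu$ of size at most $\mu$ is contained in a null Baire set. List $2^\mu$ in type $\mu^+$. For $\alpha<\mu^+$, let $F_\alpha$ be a closed $G_\delta$ of measure at least $\frac12$ which misses the first $\alpha$ points. No point lies in $\mu^+$ of the $F_\alpha$. Thus $MP(\mu^+)$ fails, and so does $HP(\mu^+)$, by the theorem of Plebanek quoted in §0.

Let $\rho$ be a strong limit of cofinality $\mu^+$, and let $A=\rho\cup\{\infty\}$ be the 1-point compactification of a discrete $\rho$. Let
$$X=\{(x,y)\in2^\mu\times A^{\mu^+}:\ \forall\alpha\ (x\in F_\alpha\ \text{ or }\ y(\alpha)=\infty)\}.$$
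Then $X$ is compact, and $|X|=\rho$ because $\rho^\mu=\rho$.

Given $g:\mu^+\to\rho$, send $x\in2^\mu$ to the point $(x,y)\in X$ for which $y(\alpha)=g(\alpha)$ whenever $x\in F_\alpha$. This map is Baire measurable, so it induces a measure $\nu_g$ on $X$. If $g(\alpha)\ne h(\alpha)$, the clopen set where $y(\alpha)=g(\alpha)$ has $\nu_g$-measure at least $\frac12$ and is $\nu_h$-null. So, $C(X)^*$ has density at least $\rho^{\mu^+}>\rho$. ★

## §4. A Radin Forcing.

It remains to obtain $(*)$. We shall add a club $C$ such that the element of $C$ following $\theta$ becomes $\theta^{+3}$. At a limit point $\mu$ of $C$, the products of the $\theta^+$, the $\theta^{++}$, and the $\theta^{+3}$ will have cofinalities $\mu^+$, $\mu^{++}$, and $\mu^+$, respectively. This alternation is what we use in §5. The arguments through Lemma 4.5 are adapted from the standard ones for Radin forcing; see [9]. For general facts about forcing, see [14].

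Call $\mu$ *suitable* iff $\mu$ is inaccessible, $2^\mu=2^{\mu^+}=\mu^{++}$, and there is a sequence $\langle d_i:i<\mu^+\rangle$ in ${}^\mu\mu$ which is increasing and cofinal modulo bounded sets.

Start with $GCH$ and a supercompact $\kappa$. Apply Laver's preparation [16] above $\omega_2$, so that $\kappa$ remains supercompact after any $\kappa$-directed closed forcing. Then iterate the $\kappa$-Hechler order (see [2]) $\kappa^{++}+\kappa^+$ times, with supports of size less than $\kappa$. This iteration is $\kappa$-directed closed and $\kappa^+$-$cc$, and its last $\kappa^+$ generic functions serve as the $d_i$. Call the resulting model $V$. In $V$, $\kappa$ is supercompact and suitable, $CH$ holds, and $2^{\omega_1}=\omega_2$.

For inaccessible $\mu>\theta$, let $Q(\theta,\mu)\subseteq V_\mu$ be the Lévy collapse $Col(\theta^{++},<\mu)$. It is $\mu$-$cc$, and its decreasing sequences of length less than $\theta^{++}$ have lower bounds.

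We define *nodes* $w=(\kappa_w,\langle U^w_\alpha:\alpha<\ell_w\rangle)$ by recursion on $\kappa_w$. Let $\Omega_\mu\subseteq V_\mu$ be the set of pairs $(v,q)$ such that $v$ is a node, $\kappa_v<\mu$, $\ell_v<\kappa_v^+$, and $q\in Q(\kappa_v,\mu)$. Call $A\subseteq\Omega_\mu$ *open* iff it is closed under strengthening $q$. Let
$$A\restriction v=A\cap V_{\kappa_v},\qquad A^\perp=\{(v,q)\in\Omega_\mu:\forall q'\le q\ \ (v,q')\notin A\}.$$
The *diagonal intersection* of sets $A_x$, indexed by elements of $V_\mu$, is the set of $(v,q)$ which lie in $A_x$ for all indices $x\in V_{\kappa_v}$.

**Definition.** $w=(\mu,\langle U_\alpha:\alpha<\ell\rangle)$ is a *node* iff $\mu$ is suitable, $\ell\le\mu^+$, and there are maps $\pi_\theta:H(\mu^{++})\to H(\theta^{++})$, for inaccessible $\theta<\mu$, such that $\pi_\theta(Y)=Y\cap V_\theta$ when $Y\subseteq V_\mu$, and (N1)–(N5) hold for all $\alpha<\ell$. Here, "$\alpha$-ae" means "for all $(v,q)$ in some member of $U_\alpha$".

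**(N1)** $U_\alpha$ is a proper filter of open subsets of $\Omega_\mu$. For each open $A$, it contains $A$ or $A^\perp$.

**(N2)** $U_\alpha$ is closed under diagonal intersections. For each $\eta<\mu$, $\kappa_v>\eta$ holds $\alpha$-ae.

**(N3)** Let $A$ be open. Then $A\in U_\beta$ for all $\beta<\alpha$ iff, $\alpha$-ae, $A\restriction v\in U^v_\gamma$ for all $\gamma<\ell_v$. If $A\in U_\beta$ for some $\beta<\alpha$, then, $\alpha$-ae, $A\restriction v\in U^v_\gamma$ for some $\gamma<\ell_v$.

**(N4)** If $H(\mu^{++})\models\varphi(Y_1,\dots,Y_n)$, then, $\alpha$-ae, $H(\kappa_v^{++})\models\varphi(\pi_{\kappa_v}(Y_1),\dots,\pi_{\kappa_v}(Y_n))$.

**(N5)** Let $R(v,q,y)$ be a relation which is preserved by strengthening $q$. If, $\alpha$-ae, there is a $y\in H(\kappa_v^{++})$ with $R(v,q,y)$, then there is a $Y\in H(\mu^{++})$ such that $R(v,q,\pi_{\kappa_v}(Y))$ holds $\alpha$-ae.

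An open subset of $\Omega_\mu$ is *$w$-large* iff it is in every $U_\alpha$. So, if $\ell=0$, the empty set is $w$-large. By (N2), the $U_\alpha$ are $\mu$-complete.

**Lemma 4.0.** There is a node $u$ with $\kappa_u=\kappa$ and $\ell_u=\kappa^+$.

**Proof.** Let $j:V\to M$ witness that $\kappa$ is $\kappa^{++}$-supercompact. Then $V$ and $M$ have the same nodes $w$ with $\kappa_w\le\kappa$.

The sets of the form $j(f)(\kappa)$ form an elementary submodel of $M$ which includes $\mathcal P(\kappa)$. Since $|H(\kappa^{++})|=2^\kappa$, this submodel includes $H(\kappa^{++})$. So, we can choose the $\pi_\theta$ such that $j(\theta\mapsto\pi_\theta(Y))(\kappa)=Y$ for each $Y\in H(\kappa^{++})$.

Suppose we have the node $u\restriction\alpha=(\kappa,\langle U_\beta:\beta<\alpha\rangle)$, where $\alpha<\kappa^+$. There are at most $\kappa^{++}$ open $A\subseteq\Omega_\kappa$, and $M$ is closed under $\kappa^+$-sequences. So, there is a decreasing sequence $\langle q_\zeta:\zeta<\kappa^{++}\rangle$ in $Q(\kappa,j(\kappa))^M$ such that for each open $A$, some $(u\restriction\alpha,q_\zeta)$ lies in $j(A)\cup j(A^\perp)$. Let
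$$U_\alpha=\{A\text{ open}:\ \exists\zeta\ \ (u\restriction\alpha,q_\zeta)\in j(A)\}.$$

Then (N1) is clear. (N2) holds because any $\kappa$ of the $\zeta$ are bounded. (N3) holds because $j(A)\cap V_\kappa=A$, and (N4) holds by the choice of the $\pi_\theta$. For (N5), take $Y$ and $\zeta$ such that $j(R)(u\restriction\alpha,q_\zeta,Y)$. ★

Let $w$ be a node, $\mu=\kappa_w$, and let $\eta<\mu$ be $\omega$ or inaccessible. A condition in $\mathbb R(\eta,w)$ is a finite sequence of *blocks* $(q_i,w_i,A_i)$ $(i\le k)$, where:

- the $w_i$ are nodes, $\eta<\kappa_{w_0}<\dots<\kappa_{w_k}$, $w_k=w$, and $\ell_{w_i}<\kappa_{w_i}^+$ for $i<k$;
- $A_i$ is $w_i$-large;
- $q_i\in Q(\kappa_{w_{i-1}},\kappa_{w_i})$, reading $\eta$ for $\kappa_{w_{-1}}$.

We extend a condition by replacing each block $(q,v,A)$ by a string of blocks $(q_0,v_0,B_0),\dots,(q_n,v_n,B_n)$ such that $v_n=v$, $q_0\le q$, each $B_i\subseteq A$, and $(v_i,q_{i+1})\in A$ for $i<n$. This relation is transitive because large sets are open. Below a condition in which $v\ne w$ occurs, the order factors as a product of corresponding parts of $\mathbb R(\eta,v)$ and $\mathbb R(\kappa_v,w)$.

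The *stem* of a condition is what remains when $w$ and the last large set $A$ are deleted. We write the condition as $(t,A)$, where $t\in V_\mu$ is its stem. Conditions with the same stem are compatible. So, $\mathbb R(\eta,w)$ is $\mu^+$-$cc$, and it has size at most $\mu^{++}$.

The stems with last node $v$ are the $s^\frown r$ with $(s,r)\in\mathbb R(\eta,v)\times Q(\kappa_v,\mu)$. The stems with no node are the elements of $Q(\eta,\mu)$. A *refinement* of a stem is an extension of it in the relevant one of these orders.

If $t=s^\frown r\in V_{\kappa_v}$ (where $s$ may be empty), $\kappa_v>\eta$, $(v,r')\in\Omega_\mu$, and $b$ is $v$-large, let $t[v,b,r']$ be the stem $s^\frown(r,v,b)^\frown r'$. By (N2) and (N3), for each condition $(t,A)$ and each $\alpha<\ell_w$,
$$(t[v,A\restriction v,r'],A)\le(t,A)\quad\text{for $\alpha$-ae }(v,r').\tag{1}$$

Say that a stem $t$ *forces* $\sigma$ iff $(t,A)$ forces $\sigma$ for some $A$. This passes to refinements of $t$.

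**Lemma 4.1.** Suppose $A_t$ is $w$-large for each stem $t$, and $A$ is the diagonal intersection of the $A_t$. Then $(t,A)$ forces everything that $(t,A_t)$ does.

**Proof.** Take any extension of $(t,A)$. From its large sets above the last node of $t$, remove the pairs $(v,q)$ with $t\notin V_{\kappa_v}$. The result is a condition, by (N2), and it extends $(t,A_t)$. ★

**Lemma 4.2.** For each sentence $\sigma$ of the forcing language, there is a $w$-large $A_\sigma$ such that if $(v,r)\in A_\sigma$ and $t[v,b,r]$ forces $\sigma$, then $t$ forces $\sigma$.

**Proof.** Let $Z_t$ be the open set of $(v,r)$ such that $t[v,b,r]$ forces $\sigma$ for some $b$. It is enough to show that if $Z_t\in U_\alpha$ for some $\alpha$, then $t$ forces $\sigma$. We can then let $A_\sigma$ be the diagonal intersection of the $Z_t^\perp$, over those $t$ which do not force $\sigma$.

Assume $Z_t\in U_\alpha$. By (N5) and (N4), there is an open $B\subseteq\Omega_\mu$ such that $U_\alpha$ contains
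$$Z=\{(v,r):\ B\restriction v\text{ is $v$-large, and }t[v,B\restriction v,r]\text{ forces }\sigma\}.$$
By (N3), each $U_\beta$ with $\beta<\alpha$ contains $B$, and hence contains
$$B'=\{(v,r)\in B:\ B\restriction v\text{ is $v$-large}\}.$$
Again by (N3), each $U_\beta$ with $\beta>\alpha$ contains
$$Z'=\{(v,r):\ Z\restriction v\in U^v_\gamma\text{ for some }\gamma\}.$$
By Lemma 4.1, fix $A$ such that $(t',A)$ forces $\sigma$ whenever $t'$ does. Then $A^*=A\cap(B'\cup Z\cup Z')$ is $w$-large. We show that every $p\le(t,A^*)$ has an extension which forces $\sigma$.

Let $(r_i,v_i,B_i)$ $(i\le n)$ be the blocks of $p$ which replace the last block of $(t,A^*)$. Let $k$ be least such that $k=n$ or $(v_k,r_{k+1})\notin B'$.

If $k<n$ and $(v_k,r_{k+1})\in Z$, replace $B_i$ by $B_i\cap B$ for all $i\le k$. The result is a condition which extends $(t[v_k,B\restriction v_k,r_{k+1}],A)$, so it forces $\sigma$.

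Otherwise, $Z\restriction v_k\in U^{v_k}_\gamma$ for some $\gamma$. By (1), applied at $v_k$, there is a $(v,r)\in Z\cap B_k$ for which we may replace block $k$ by the two blocks $(r_k,v,B_k\restriction v)$ and $(r,v_k,B_k)$. Now argue as in the previous paragraph, using $(v,r)$. ★

We need the following form of Easton's Lemma. Suppose $P$ is $\theta^+$-$cc$, decreasing sequences of length less than $\theta^+$ in $Q$ have lower bounds, and $D$ is dense open in $P\times Q$. Then the set of $r$ for which $\{s:(s,r)\in D\}$ is dense in $P$ is dense open in $Q$. To see this, build a maximal antichain in $P$ while decreasing $r$.

**Lemma 4.3.** $\mathbb R(\eta,w)$ adds no subsets of $\eta^+$.

**Proof.** Every stem $t$ has a refinement which decides a given $\sigma$. Namely, extend $(t,A_\sigma\cap A_{\neg\sigma})$ to decide $\sigma$, and use Lemma 4.2 to delete the new nodes above $t$, from the top down.

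Now induct on $\kappa_w$. Let $\dot x$ name a subset of $\eta^+$, and fix a condition. If its stem has no node, the closure of $Q(\eta,\mu)$ and the completeness of the filters let us decide all the sentences "$\zeta\in\dot x$" at once.

Suppose its stem is $s^\frown r$, with last node $v$. By Easton's Lemma and closure, we may strengthen $r$ so that for each $\zeta<\eta^+$, the set of $s'\in\mathbb R(\eta,v)$ for which $s'^\frown r$ decides "$\zeta\in\dot x$" is dense. Shrink the last large set by Lemma 4.1. The resulting condition forces that $\dot x$ lies in the extension by $\mathbb R(\eta,v)$, and hence in $V$. ★

Let $G$ be $\mathbb R(\omega,u)$-generic. Let $C$ be the set of all $\kappa_v$ such that $v\ne u$ occurs in a member of $G$. For such $v$, let $G_v$ be the induced generic filter on $\mathbb R(\omega,v)$.

**Lemma 4.4.** In $V[G]$:

a. $C$ is club in $\kappa$. If $v\neq u$ occurs in $G$, then $\kappa_v$ is a limit point of $C$ iff $\ell_v>0$, and every subset of $(\kappa_v^+)^V$ is in $V[G_v]$.

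b. If $\theta\in C\cup\{\omega\}$, then $\theta$ is a cardinal, $\theta^+$ and $\theta^{++}$ are as in $V$, and the next element of $C$ is $\theta^{+3}$.

c. $CH$ holds, $2^{\omega_1}=\omega_2$, and $2^\theta=2^{\theta^+}=\theta^{++}$ for $\theta\in C$.

**Proof.** By (1), $C$ is unbounded in $\kappa$, and in each $\kappa_v$ with $\ell_v>0$. If $\ell_v=0$, some condition in $G$ has the empty set attached to $v$. $C$ is closed because, given $\beta$, we may shrink the large set of the first node above $\beta$ so that it allows no new nodes at or below $\beta$.

Let $\theta=\kappa_v\in C$, and factor at $v$. The upper factor adds no subsets of $\theta^+$. After forcing with it, $\mathbb R(\omega,v)$ is still $\theta^+$-$cc$, since it has only $\theta$ stems. Its conditions are coded by subsets of $\theta$, so its nice names for subsets of $\theta^+$ are all in $V$. This proves (a). The chain condition and a count of names now show that $\theta^+$ and $\theta^{++}$ are preserved, and that $2^\theta=2^{\theta^+}=\theta^{++}$. The assertions about $\omega$, $\omega_1$, $\omega_2$ follow directly from Lemma 4.3.

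If $\theta'=\kappa_{v'}$ is the next element of $C$, then $V[G_{v'}]$ is an extension by $\mathbb R(\omega,v)\times Q(\theta,\theta')$, where the first factor is omitted if $\theta=\omega$. So, $\theta'$ becomes $\theta^{+3}$. Limit points of $C$ are then limits of cardinals. ★

**Lemma 4.5.** $\kappa$ is inaccessible in $V[G]$.

**Proof.** Only regularity is in question. Let $\dot f$ name a function from some $\delta<\kappa$ into $\kappa$. Call a stem $t$ *$\xi$-decisive* iff it forces a value $c(t,\xi)$ for $\dot f(\xi)$ in $\mathbb R(\omega,u)$. All the orders $\mathbb R(\omega,u\restriction\alpha)$ have the same stems. We claim that for all large $\alpha<\kappa^+$, the conditions with $\xi$-decisive stems are dense in $\mathbb R(\omega,u\restriction\alpha)$.

Let $S_\alpha$ be the set of $t$ such that some $(t,B)\in\mathbb R(\omega,u\restriction\alpha)$ has no extension with a $\xi$-decisive stem. These subsets of $V_\kappa$ decrease with $\alpha$, so they have an eventual value $S$. Note that $S$ is closed under refinement and contains no $\xi$-decisive stem. For $t\in S$, the set
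$$\{(v,r):\ t[v,b,r]\in S\text{ for some }b\}$$
is $u$-large, as we see by applying (1) to $u\restriction\alpha$ for arbitrarily large $\alpha$. Let $A$ be the diagonal intersection of these sets.

Suppose $t\in S$. Extend $(t,A)$ to a condition with a $\xi$-decisive stem $t'$. Then $t'$ is obtained from a refinement of $t$ by finitely many operations $[v,b,r]$ with $(v,r)\in A$. By shrinking each $b$ in turn, we can stay within $S$. So, some refinement of $t'$ is in $S$, which is impossible. Thus $S=\emptyset$, proving the claim.

Fix one $\alpha$ which works for all $\xi<\delta$. By the definition of $U_\alpha$ from $j$, the following holds $\alpha$-ae: for each $\xi<\delta$, the conditions with $\xi$-decisive stems are dense in $\mathbb R(\omega,v)$, and $c(t,\xi)<\kappa_v$ for all $\xi$-decisive $t\in V_{\kappa_v}$.

Given any condition, shrink its last large set $A$ so that $(t,A)$ forces $\dot f(\xi)=c(t,\xi)$ whenever $t$ is $\xi$-decisive. Then add such a $v$ by (1). The result forces that the range of $\dot f$ is contained in $\kappa_v$. ★

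Now fix a limit point $\mu=\kappa_w<\kappa$ of $C$. Let $\pi_\theta$ and $d_i$ be the associated objects in $V$. "For large $\theta$" will mean "for all sufficiently large $\theta\in C\cap\mu$".

**Lemma 4.6.** In $V[G]$:

a. If $H(\mu^{++})^V\models\varphi(Y_1,\dots,Y_k)$, then $H(\theta^{++})^V\models\varphi(\pi_\theta(Y_1),\dots,\pi_\theta(Y_k))$ for large $\theta$.

b. If $n\in\{1,2\}$ and $f\in\prod_{\theta\in C\cap\mu}\theta^{+n}$, there is a $\beta<\mu^{+n}$ such that $f(\theta)<\pi_\theta(\beta)$ for large $\theta$.

c. If $f\in\prod_{\theta\in C\cap\mu}\theta^{+3}$, there is an $i<\mu^+$ such that $f(\theta)<d_i(\theta)$ for large $\theta$. For each $i$, $d_i(\theta)<\theta^{+3}$ for large $\theta$.

**Proof.** If $A$ is $w$-large, then some condition in $G_w$ has its last large set inside $A$. So, all the later nodes below $w$ come from $A$. This gives (a), by (N4). It also gives the last sentence of (c), since the set of pairs $(v,r)$ with $\kappa_v$ closed under $d_i$ is $w$-large by (N2).

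Now let $f$ be as in (b) or (c), and put $n=3$ in case (c). Then $f\in V[G_w]$. Let $\dot f$ be an $\mathbb R(\omega,w)$-name for it, forced to be in the product. In particular, $\dot f(\theta)$ is forced to be below the next element of $C$. Call a stem $t$ with last node $v$ *decisive* iff it forces a value $c(t)$ for $\dot f(\kappa_v)$.

Every stem $t$ with last node $v$ has a decisive refinement. To see this, let $A$ be the diagonal intersection of the sets $A_\sigma$, where $\sigma$ is "$\dot f(\theta)=c$" and is indexed by $(\theta,c)$. Extend $(t,A)$ to force $\dot f(\kappa_v)=c$ for some $c$. Every new node above $v$ lies above $c$. So, Lemma 4.2 lets us delete these nodes.

Let $B$ be the set of $(v,r)$ such that $s^\frown r$ is decisive for densely many $s\in\mathbb R(\omega,v)$. By Easton's Lemma, $B$ is open and $B^\perp=\emptyset$, so $B$ is $w$-large. For $(v,r)\in B$, let $h(v,r)$ be the supremum of the values $c(s^\frown r)$. There are at most $\kappa_v$ such values, by the chain condition, and $h(v,r)$ does not change when $r$ is strengthened. By Lemma 4.1 and genericity, for any $w$-large $B'\subseteq B$ we have:
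$$\text{for large $\theta$, there is a $(v,r)\in B'$ with $\kappa_v=\theta$ and $f(\theta)\le h(v,r)$.}\tag{2}$$

If $n\le2$, then $h(v,r)<\kappa_v^{+n}$. By (N5) and (N4), for each $\alpha<\ell_w$ there is a $\beta_\alpha<\mu^{+n}$ such that $h(v,r)<\pi_{\kappa_v}(\beta_\alpha)$ holds $\alpha$-ae. Since $\ell_w<\mu^+$, the supremum $\beta$ of the $\beta_\alpha$ is below $\mu^{+n}$. By (N4), $h(v,r)<\pi_{\kappa_v}(\beta)$ on a $w$-large set. Now apply (2).

If $n=3$, note that for each $\theta$ there are fewer than $\mu$ nodes $v$ with $\kappa_v=\theta$. For each of them, $h(v,\cdot)$ takes fewer than $\mu$ values, since $Q(\theta,\mu)$ is $\mu$-$cc$. So by (2), $f$ is eventually bounded by a member of ${}^\mu\mu\cap V$, and hence by some $d_i$. ★

## §5. Colorings in the Radin Extension.

Let $W$ be $V[G]$ cut off at its first inaccessible cardinal, which exists by Lemma 4.5. By Lemma 4.4, $W$ satisfies $ZFC$, $CH$, and part (1) of $(*)$. We now prove part (2).

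Fix $\mu\in W$ with $\mu>cf(\mu)=\omega$. Then $\mu=\kappa_w$ is a limit point of $C$, and Lemma 4.6 applies. We work in $V[G]$; the colorings we produce all lie in $W$. The plan is to lower the number of colors one cardinal at a time.

A *reducer* $F$ assigns to each infinite cardinal $\tau<\mu$ a map $F_{\tau^+}:\tau^+\to\tau$.

A *test of level* $n\in\{1,2,3\}$ is a sequence $\langle(\nu_k,x_k,y_k):k<\omega\rangle$, where $x_k,y_k$ are distinct ordinals below $\nu_k=\theta_k^{+n}$, and the $\theta_k\in C$ increase strictly to $\mu$. $F$ *passes* the test iff $F_{\nu_k}(x_k)\ne F_{\nu_k}(y_k)$ for some $k$. The three levels involve different cardinals, so we may define a reducer separately on each level.

**Lemma 5.0.**

a. There are reducers $F^i$ $(i<\mu^+)$ such that each test is passed by $F^i$ for all large $i$.

b. Given $\mu^+$ tests of levels 2 and 3, one reducer passes them all.

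c. We can assign to each test $s$ of level 1 a countable set $I(s)\subseteq\mu^+$ with the following property. For each $g:\mu^+\to\mu$ in $V$, there is a reducer which passes every test $s$ of level 1 such that $g$ is 1–1 on $I(s)$.

**Proof.** There are two simple maps from $\tau^+$ to $\tau$. Given $\gamma<\tau^+$, we may take a map which is 1–1 on $\gamma$. If $\tau$ is regular, fix eventually different $f_x:\tau\to\tau$ $(x<\tau^+)$; then, given $\gamma<\tau$, we may *evaluate at* $\gamma$, sending $x$ to $f_x(\gamma)$. The definitions below make sense for large $\theta$, by Lemma 4.6. Elsewhere, define the reducers arbitrarily.

For (a), let $F^i$ be 1–1 on $\pi_\theta(i)$ at $\theta^+$, evaluate at $\pi_\theta(i)$ at $\theta^{++}$, and be 1–1 on $d_i(\theta)$ at $\theta^{+3}$. For a test of level 1 or 3, apply Lemma 4.6 to $\theta_k\mapsto\max(x_k,y_k)$. For a test of level 2, apply it to the function which sends $\theta_k$ to a point of $\theta_k^+$ beyond which $f_{x_k}$ and $f_{y_k}$ differ. The bounds $\pi_\theta(i)$ and $d_i(\theta)$ are increasing in $i$ modulo bounded sets of $\theta$, so all large $i$ work.

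For (b), each test gives a function into the $\theta_k^{++}$. At level 2 it is $\max(x_k,y_k)$, and at level 3 it is a point beyond which $f_{x_k}$ and $f_{y_k}$ differ. By Lemma 4.6, there is a single $\beta<\mu^{++}$ such that $\pi_\theta(\beta)$ eventually bounds each of these $\mu^+$ functions. Let $F$ be 1–1 on $\pi_\theta(\beta)$ at $\theta^{++}$, and evaluate at $\pi_\theta(\beta)$ at $\theta^{+3}$.

For (c), given $s$, choose $\beta<\mu^+$ such that $x_k,y_k<\pi_{\theta_k}(\beta)$ for large $k$. In $V$, choose a map $e$ from $\mu$ onto $\beta$. For large $k$, $e_k=\pi_{\theta_k}(e)$ maps $\theta_k$ onto $\pi_{\theta_k}(\beta)$, so we can write $x_k=e_k(\zeta_k)$ and $y_k=e_k(\zeta'_k)$. Let $I(s)$ consist of all the $e(\zeta_k)$ and $e(\zeta'_k)$.

Given $g$, let $F_{\theta^+}=\pi_\theta(g)$. The relations $e(\zeta)=e(\zeta')$ and $g(e(\zeta))=g(e(\zeta'))$ are subsets of $V_\mu$. By Lemma 4.6(a), for large $\theta$ their restrictions to $\theta$ are the corresponding relations for $\pi_\theta(e)$ and $\pi_\theta(g)$. The first relation shows that $e(\zeta_k)\ne e(\zeta'_k)$ for large $k$. If $g$ is 1–1 on $I(s)$, the second then shows that $F$ passes $s$. ★

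We shall color the set ${}^\mu2$, which has size $\mu^{++}$. Let $T=\{(\nu,x):x<\nu<\mu\}$. Fix cardinals $\mu_k$ increasing to $\mu$. Define $h_k:{}^\mu2\to T$ by $h_k(z)=(2^{\mu_k},x)$, where $x$ is the position of $z\restriction\mu_k$ in a fixed enumeration.

For each infinite ordinal $\nu<\mu$ which is not a regular cardinal, fix a partition of $\nu$ into pieces $P_j$ $(j<\nu')$, with $\nu'<\nu$ and each $|P_j|<\nu$. Enumerate each piece in the order type of its cardinality. If $x$ is element number $y$ of $P_j$, let
$$p_0(\nu,x)=(\nu',j),\qquad p_1(\nu,x)=(|P_j|,y).$$
A reducer $F$ also acts on $T$, sending $(\tau^+,x)$ to $(\tau,F_{\tau^+}(x))$. Extend all these maps to $T$ by the identity.

Suppose we are given reducers $F^i$ $(i<\mu^+)$. For countable $E\subseteq\mu^+$, let $\mathcal H(E)$ be the countable set of maps obtained by following some $h_k$ by finitely many of the maps $p_0$, $p_1$, $F^i$ $(i\in E)$. For distinct $z,z'\in{}^\mu2$, let $\nu_E(z,z')$ be the least $\nu$ such that, for some $h\in\mathcal H(E)$,
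$$h(z)=(\nu,x),\quad h(z')=(\nu,y),\quad x\ne y.\tag{3}$$
Such a $\nu$ exists because of the $h_k$. Because of $p_0$ and $p_1$, the least one is either finite or a regular cardinal. So, if it is uncountable, it is a successor cardinal. It can only decrease as $E$ grows.

Let $a\subseteq{}^\mu2$ be countable. Call $E$ *good for* $a$ iff the values of $\nu_E$ on pairs from $a$ are bounded below $\mu$. If $E$ is not good for $a$, fix a test $s(a,E)$ whose terms are triples $(\nu,x,y)$ as in (3), with $z,z'\in a$ and $\nu=\nu_E(z,z')$. We take it to depend only on $a$ and $\langle F^i:i\in E\rangle$. Note that:
$$\text{if $F^i$ passes $s(a,E)$, then $\nu_{E\cup\{i\}}(z,z')<\nu_E(z,z')$ for some $z,z'\in a$.}\tag{4}$$

**Lemma 5.1.** For each countable $E$, there is a family of at most $\mu$ colorings of ${}^\mu2$ such that whenever $E$ is good for $a$, one of them separates $a$.

**Proof.** Let $g_k(z)$ list the values $h(z)$ for $h\in\mathcal H(E)$, replacing a value by $0$ if its first co-ordinate is at least $\mu_k$. If $E$ is good for $a$, some $g_k$ is 1–1 on $a$. The range of $g_k$ has size at most $\mu_k^\omega<\mu$. Compose $g_k$ with the colorings of its range given by Lemma 1.0. ★

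There are $\mu^{++}$ countable $E\subseteq\mu^+$, which is too many, so we restrict them. For each $j<\mu^+$ of cofinality $\omega_1$, fix a club $c_j\subseteq j$ of order type $\omega_1$. For $\xi\le\mu^+$, let $\mathcal E_\xi$ be the family of countable sets which are contained in some $c_j$ with $j<\xi$. Then $|\mathcal E_\xi|\le\mu$ for $\xi<\mu^+$, and $|\mathcal E_{\mu^+}|\le\mu^+$.

**Lemma 5.2.** Let $a\subseteq{}^\mu2$ be countable, $\xi\le\mu^+$, and $cf(\xi)>\omega_1$. Suppose that whenever $E\in\mathcal E_\xi$ is not good for $a$, $F^i$ passes $s(a,E)$ for all large $i<\xi$. Then some $E\in\mathcal E_\xi$ is good for $a$.

**Proof.** Suppose not. Choose a continuous increasing sequence $\langle i_\zeta:\zeta<\omega_1\rangle$ below $\xi$ such that $F^i$ passes $s(a,E)$ whenever $i_{\zeta+1}\le i<\xi$, $E\in\mathcal E_\xi$, and $E\subseteq\{i_\eta:\eta\le\zeta\}$. This is possible because, by $CH$, there are at most $\omega_1$ sets $E$ to consider at each step.

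Let $j<\xi$ be the supremum of the $i_\zeta$. Then $D=c_j\cap\{i_\zeta:\zeta<\omega_1\}$ has order type $\omega_1$, and its proper initial segments are in $\mathcal E_\xi$. If $i\in D$ and $i'$ is the next element of $D$, then $F^{i'}$ passes $s(a,D\cap(i+1))$. So by (4), as $E$ runs through the initial segments of $D$, there are uncountably many steps at which some $\nu_E(z,z')$ drops. But $a$ has only countably many pairs, and the value at each pair can drop only finitely often. ★

**Theorem 5.3.** $W$ satisfies $(*)$.

**Proof.** First, use the reducers of Lemma 5.0(a). By Lemma 5.2, with $\xi=\mu^+$, each countable $a$ has a good set in $\mathcal E_{\mu^+}$. So, $sep(\mu^{++})\le\mu^+$ by Lemma 5.1.

Now let $a_\xi$ $(\xi<\mu^+)$ be countable sets. We may assume that they are subsets of ${}^\mu2$. We define a new sequence of reducers $F^i$ by recursion.

At stage $i$, consider the tests $s(a_\xi,E)$ such that $\xi<\mu^+$, $E\in\mathcal E_\xi$, $E\subseteq i$, and $E$ is not good for $a_\xi$. These are already defined, and there are at most $\mu$ of them for each $\xi$. On levels 2 and 3, let $F^i$ pass all of these tests, by Lemma 5.0(b).

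For level 1, choose a club $D_i\subseteq\mu^+$ such that whenever $\xi<\xi'\in D_i$, we have $I(s(a_\xi,E))\subseteq\xi'$ for each of these tests of level 1. By Lemma 4.4(a) and the $\mu^+$-$cc$ of $\mathbb R(\omega,w)$, we may take $D_i\in V$. In $V$, choose $g_i:\mu^+\to\mu$ which is 1–1 on $i\cup[\xi,\xi')$ whenever $\xi<\xi'$ are consecutive elements of $D_i\setminus i$. To do this, use one half of $\mu$ for $i$, and the other half for each of the intervals. On level 1, let $F^i$ be the reducer which Lemma 5.0(c) provides for $g_i$.

Let $S$ be the stationary set of $\xi<\mu^+$ such that $cf(\xi)=\omega_2$ and $\xi\in D_i$ for all $i<\xi$. Suppose that $\xi\in S$, and that $E\in\mathcal E_\xi$ is not good for $a_\xi$. Let $s=s(a_\xi,E)$. For all large $i<\xi$, we have $E\subseteq i$, and also $I(s)\cap\xi\subseteq i$ if $s$ has level 1. For all such $i$, $F^i$ passes $s$.

By Lemma 5.2, for each $\xi\in S$ there are a $j<\xi$ and a countable $E\subseteq c_j$ which is good for $a_\xi$. By the Pressing Down Lemma and $CH$, a single $E$ is good for $\mu^+$ of the $a_\xi$. By Lemma 5.1, one coloring separates $\mu^+$ of these. ★

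Theorem 0.0 now follows from Theorem 5.3, Corollary 2.4, and Theorem 3.1.
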